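\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumitem}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

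\title[Commuting dilations over simplices]{Commuting dilations over simplices and hidden variables for Werner states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{47A20, 46L07, 81P15, 81P40}
\keywords{Commuting dilation, dilation constant, joint measurability, Werner state, local hidden state model}

\begin{abstract}
Let $K$ be a product of simplices, and let $A$ be a tuple of traceless selfadjoint $n\times n$ matrices with joint numerical range in $K$.
We prove that $A$ can be dilated to $-nB$, where $B$ is a tuple of commuting selfadjoint operators with joint spectrum in $K$.
No negative constant of smaller modulus works for all $K$ and $A$.
The construction shows that the Werner state on $\bC^n\otimes\bC^n$ with visibility $\eta$ has a local hidden state model for \emph{all} positive operator valued measures if and only if
\[
\eta\leq 1-\frac1n .
\]
Werner reached this value for projective measurements in 1989, and the extension to general measurements was known only for $n=2$.
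We also show that the best positive dilation constant is asymptotic to $n/\log n$.
Thus the visibility at which all measurements on $\bC^n$ become jointly measurable under white noise is asymptotic to $(\log n)/n$, as it is for projective measurements.
\end{abstract}

\maketitle

\section{Introduction}

Let $A=(A_1,\ldots,A_d)$ and $B=(B_1,\ldots,B_d)$ be tuples of operators on Hilbert spaces $\cH\subseteq\cK$, respectively, and let $c\in\bR$.
We write $A\prec cB$, and call $cB$ a \emph{dilation} of $A$, if
\[
A_i=c\,P_\cH B_i\big|_\cH,\qquad i=1,\ldots,d .
\]
Noncommuting operators have commuting normal dilations if one is willing to pay with a large $|c|$, and a basic task of the theory is to find the exact price.
For $d$ selfadjoint contractions it is $\sqrt d$ \cite{PSS18}.
Gerhold and Shalit \cite{GS22} asked for the corresponding constant $C_d$ for arbitrary contractions, and computed the price for pairs of $q$-commuting unitaries.
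Their work, together with the upper bounds in \cite{Tho26,DM26}, places $C_2$ between $1.5437$ and $\pi/2$.

Two of the motivations given in \cite{GS22} are spectrahedral inclusion and quantum information.
In both subjects it is natural to fix the size $n$ of the matrices and let their number be arbitrary.
When $A$ and $B$ are constrained by a cube, the optimal constant of this kind was found by Helton, Klep, McCullough and Schweighofer \cite{HKMS19} for real matrices, and by Bluhm and Nechita \cite{BN22} for complex ones.
A cube is a product of intervals, and an interval describes a measurement with two outcomes.
To treat arbitrary measurements one has to replace the intervals by simplices \cite{BN20}.
This leads to the following question.

\begin{problem}\label{prob:main}
Fix $n\geq2$. Call $c\in\bR\setminus\{0\}$ \emph{admissible} if the following holds for every $d$ and every product of simplices $K\subseteq\bR^d$: whenever $A$ is a $d$-tuple of traceless selfadjoint $n\times n$ matrices with joint numerical range in $K$, there is a commuting selfadjoint tuple $B$ with joint spectrum in $K$ such that $A\prec cB$.
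Which constants are admissible?
\end{problem}

The trace condition only fixes the center of scaling, and it can be arranged by translating $A$ and $K$.
Since $K$ need not be symmetric, the sign of $c$ matters, so there are two optimal constants to be found.

Each sign corresponds to a well known problem in the foundations of quantum mechanics.
A constant $c$ is admissible exactly when the map
\begin{equation}\label{eq:Phi}
\Phi_t(X)=tX+(1-t)\tau(X)I,\qquad \tau=\tfrac1n\Tr,
\end{equation}
with $t=1/c$, makes every finite family of positive operator valued measures (POVMs) on $\bC^n$ jointly measurable (Proposition \ref{prop:equiv}).
Through the correspondence between joint measurability and steering \cite{QVB14,UMG14}, negative constants concern local hidden state models for the \emph{Werner states}
\begin{equation}\label{eq:Werner}
W_\eta=\eta\,\frac{I-F}{n(n-1)}+(1-\eta)\frac{I}{n^2},\qquad 0\leq\eta\leq1,
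\end{equation}
where $F$ is the flip on $\bC^n\otimes\bC^n$ and $t=-\eta/(n-1)$.
Positive constants concern the isotropic states, or equivalently the amount of white noise that destroys all incompatibility \cite{HKRS15}.

In 1989 Werner \cite{Wer89} showed that $W_\eta$ is entangled for $\eta>\frac1{n+1}$, and that it nevertheless has a hidden variable model for all \emph{projective} measurements when $\eta\leq 1-\frac1n$.
Wiseman, Jones and Doherty \cite{WJD07} proved that this range is optimal for local hidden state models.
Werner's paper left open whether the same states have a model for all POVMs.
Barrett \cite{Bar02} constructed one for
\begin{equation}\label{eq:Barrett}
\eta\leq\frac{(3n-1)(n-1)^{n-1}}{(n+1)n^n}\sim\frac{3}{en}.
\end{equation}
Nguyen and G\"uhne \cite{NG20} reached $\frac{1+(n-1)^{n+1}n^{-n}}{n+1}$, which tends to $1/e$.
The case $n=2$ was settled in 2024 by Renner \cite{Ren24} and by Zhang and Chitambar \cite{ZC24}, with arguments that rely on the geometry of the Bloch sphere.
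To our knowledge, the question has remained open for every $n\geq3$.

We answer it in all dimensions.
The main result, Theorem \ref{thm:main}, is that
\[
\text{a negative constant $c$ is admissible}\quad\Longleftrightarrow\quad c\leq -n .
\]
Necessity is the known projective bound, which we recall in Proposition \ref{prop:lower}.
Sufficiency is new, and comes from Theorem \ref{thm:negative}.
That theorem also shows that $W_\eta$ has a local hidden state model for all POVMs on the whole of Werner's range $\eta\leq1-\frac1n$ (Theorem \ref{thm:LHS}).
In Corollary \ref{cor:powers} we apply it to contractions, and obtain commuting unitaries that reproduce all of their powers with a single constant.

On the positive side, the threshold for projective measurements is $t=\frac{H_n-1}{n-1}$, where $H_n=1+\frac12+\cdots+\frac1n$ \cite{APBTA07,WJD07}.
For POVMs, Almeida et al.\ \cite{APBTA07} obtained the value on the right of \eqref{eq:Barrett}, and the simulation theorem of Kotowski and Oszmaniec \cite{KO25} gives a small constant multiple of the projective threshold.
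We prove that the least positive admissible constant $c_n$ satisfies
\[
c_n=(1+o(1))\frac{n}{\log n},
\]
so that no constant factor is lost (Theorem \ref{thm:positive} and Corollary \ref{cor:asymp}).

Here is the idea of the main construction.
Werner's model assigns to a random vector the index of its smallest coordinate.
We replace this rule by a random walk which starts near the hyperplane where one coordinate vanishes.
Each step picks a direction of the POVM at random and adds a fixed amount to the squared modulus of that coordinate, without changing the mean of the vector.
The resulting change in the second moments is linear in the chosen rank one projection.
After averaging, it is therefore the same for every POVM as for an orthonormal basis.

The probabilistic ingredients are classical.
Steps orthogonal to the current position appear in balancing games \cite{Spe77}, and the geometric series in Section \ref{sec:optimal} is the regeneration decomposition of an invariant measure, as in \cite{Num78}.
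The recursion in Section \ref{sec:positive} is modelled on the stick breaking construction of the Dirichlet process \cite{Set94}.

\begin{remark}
We do not find the exact value of $c_n$ for $n\geq3$.
Our results also leave open the problems in which the number of operators is fixed and their size is not, such as the value of $C_2$ or its analogue for measurements studied in \cite{DF26}.
\end{remark}

\section{Some facts about POVMs and dilations}

Throughout, $n\geq2$ is fixed.
Vectors are columns, and $\langle x,y\rangle=x^*y$.
We abbreviate ``unital completely positive'' to UCP, and refer to \cite{Pau02} for the dilation theorems of Stinespring and Sz.-Nagy.
The material in this section is standard.

\begin{definition}
A \emph{POVM} is a finite tuple $E=(E_1,\ldots,E_m)$ of positive semidefinite matrices in $M_n$ with sum $I$.
Finite tuples $E^1,\ldots,E^r$ of matrices are \emph{jointly measurable} if there is a POVM $(G_\bj)$, indexed by $\bj=(j_1,\ldots,j_r)$, such that
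\[
\sum_{\bj\,:\,j_k=j}G_\bj=E^k_j\qquad\text{for all } k,j .
\]
We call $(G_\bj)$ a \emph{joint POVM}.
Let $\cJ_n$ be the set of all $t\in\bR$ such that $\Phi_t(E^1),\ldots,\Phi_t(E^r)$ are jointly measurable for every finite family of POVMs $E^1,\ldots,E^r$.
\end{definition}

The set $\cJ_n$ is a closed interval containing $0$.
Indeed, $\Phi_t$ is affine in $t$, the POVMs with a given index set form a compact convex set, and $\Phi_0$ takes scalar values.

\begin{proposition}\label{prop:equiv}
Let $c\neq0$ and put $t=1/c$. Then the following conditions are equivalent.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item $c$ is admissible.
\item $t\in\cJ_n$.
\item Given compact metric spaces $X_1,\ldots,X_r$ and UCP maps $\phi_k\colon C(X_k)\to M_n$, there are unital $*$-representations $\rho_k$ of $C(X_k)$ on a Hilbert space $\cK\supseteq\bC^n$, with commuting ranges, such that
\[
\Phi_t(\phi_k(f))=P_{\bC^n}\rho_k(f)\big|_{\bC^n},\qquad f\in C(X_k),\quad k=1,\ldots,r .
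\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Delta\subseteq\bR^{m-1}$ be a simplex with vertices $v_1,\ldots,v_m$ and barycentric coordinates $\ell_1,\ldots,\ell_m$.
A selfadjoint tuple $A$ has numerical range in $\Delta$ exactly when the matrices $E_j=\ell_j(A)$ form a POVM, and then $A=\sum_jv_jE_j$.
If $A$ is traceless, then $\tau(E_j)=\ell_j(0)$, and therefore
\begin{equation}\label{eq:bary}
\ell_j(tA)=\Phi_t(E_j).
\end{equation}
Every POVM $E$ comes from a traceless tuple in this way: translate a simplex so that $\sum_j\tau(E_j)v_j=0$, and put $A=\sum_jv_jE_j$.

$(1)\Rightarrow(2)$.
Represent $E^k$ by a traceless tuple $A^k$ and a simplex $\Delta_k$ with barycentric coordinates $\ell^k_j$.
By (1), the tuple $(tA^1,\ldots,tA^r)$ is the compression of a commuting selfadjoint tuple $(B^1,\ldots,B^r)$ with joint spectrum in $\prod_k\Delta_k$.
The operators $\prod_k\ell^k_{j_k}(B^k)$ are positive.
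By \eqref{eq:bary}, their compressions form a joint POVM for the $\Phi_t(E^k)$.

$(2)\Rightarrow(3)$.
Fix $\delta>0$.
On each $X_k$ choose a finite partition of unity $(h^k_j)_j$ whose supports are nonempty and have diameter less than $\delta$, and choose $x^k_j$ in the support of $h^k_j$.
Let $(G_\bj)$ be a joint POVM for the tuples $(\Phi_t(\phi_k(h^k_j)))_j$.
Define a UCP map on $C(X_1\times\cdots\times X_r)$ by
\[
\Psi_\delta(f)=\sum_\bj f(x^1_{j_1},\ldots,x^r_{j_r})\,G_\bj .
\]
If $f$ depends only on the $k$th variable, then $\Psi_\delta(f)=\Phi_t\phi_k\bigl(\sum_jf(x^k_j)h^k_j\bigr)$, which tends to $\Phi_t\phi_k(f)$ as $\delta\to0$.
The UCP maps into $M_n$ are compact in the topology of pointwise convergence.
Take a cluster point of $\Psi_\delta$ as $\delta\to0$, and restrict its Stinespring representation to the subalgebras $C(X_k)$.

$(3)\Rightarrow(1)$.
Write $K=\prod_k\Delta_k$ and, correspondingly, $A=(A^1,\ldots,A^r)$.
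Let $X_k$ be the vertex set of $\Delta_k$.
The POVM attached to $A^k$ defines a UCP map $\phi_k$ on $C(X_k)$ that sends the coordinate functions to the entries of $A^k$.
Let $B^k$ be the image of the coordinate functions under $\rho_k$.
Then $B=(B^1,\ldots,B^r)$ is a commuting selfadjoint tuple with joint spectrum in $K$, and its compression is $\Phi_t(A)=tA$.
\end{proof}

All our joint POVMs will be built from one measure.
Let $\gamma$ be the standard Gaussian measure on $\bC^n$, with density $\pi^{-n}e^{-\|x\|^2}$.
In any orthonormal basis, the coordinates of a vector with law $\gamma$ are independent.
Each has the form $\sqrt u\,e^{i\vartheta}$, where $u$ is exponential with mean $1$, and $\vartheta$ is uniform modulo $2\pi$ and independent of $u$.
For a probability measure $\mu$ on $\bC^n$ with finite second moments, we write
\[
M(\mu)=\int xx^*\,d\mu(x).
\]
In particular $M(\gamma)=I$.

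\begin{definition}\label{def:G}
Let $\cG_n$ be the set of all $t\in\bR$ with the following property: for every POVM $E$ there are Borel functions $f_j\geq0$ on $\bC^n$, with $\sum_jf_j=1$, such that
\begin{equation}\label{eq:response}
\Phi_t(E_j)=\int f_j(x)\,xx^*\,d\gamma(x)\qquad\text{for all } j .
\end{equation}
\end{definition}

By a \emph{tight frame} we mean unit vectors $p_1,\ldots,p_m\in\bC^n$ and weights $w_1,\ldots,w_m>0$ such that the projections $P_j=p_jp_j^*$ satisfy
\begin{equation}\label{eq:tight}
\sum_jw_jP_j=\frac1nI .
\end{equation}
Taking the trace gives $\sum_jw_j=1$.

\begin{lemma}\label{lem:criterion}
The set $\cG_n$ is a closed interval, and $0\in\cG_n\subseteq\cJ_n$.
A number $t$ belongs to $\cG_n$ provided that for every tight frame there are probability measures $\mu_1,\ldots,\mu_m$ on $\bC^n$ with
\begin{equation}\label{eq:criterion}
\sum_jw_j\mu_j=\gamma\qquad\text{and}\qquad M(\mu_j)=I+t(nP_j-I)\quad\text{for all } j .
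\end{equation}
\end{lemma}

\begin{proof}
The tuples $(f_1,\ldots,f_m)$ with $f_j\geq0$ and $\sum_jf_j=1$ form a convex weak-$*$ compact subset of $L^\infty(\gamma)^m$.
The right hand side of \eqref{eq:response} is linear and weak-$*$ continuous in $f_j$, and the left hand side is affine in $t$.
Hence $\cG_n$ is closed and convex.
The constant functions $f_j=\tau(E_j)$ show that $0\in\cG_n$.
If the functions $f^k_j$ satisfy \eqref{eq:response} for $E^k$, then
\[
G_\bj=\int f^1_{j_1}(x)\cdots f^r_{j_r}(x)\,xx^*\,d\gamma(x)
\]
is a joint POVM for the $\Phi_t(E^k)$. So $\cG_n\subseteq\cJ_n$.

For the last assertion it suffices to treat POVMs whose elements have rank one, since we may split each $E_j$ into rank one summands and add up the corresponding functions.
Such a POVM has the form $E_j=nw_jP_j$ for a tight frame.
By \eqref{eq:criterion} we have $w_j\mu_j\leq\gamma$, and the densities $f_j=d(w_j\mu_j)/d\gamma$ can be chosen to be nonnegative with sum $1$.
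Finally,
\[
\int f_j(x)\,xx^*\,d\gamma(x)=w_jM(\mu_j)=tE_j+(1-t)w_jI=\Phi_t(E_j).\qedhere
\]
\end{proof}

\section{A lower bound on the dilation scale}

The only obstruction we need comes from orthonormal bases.
It is due to Wiseman, Jones and Doherty \cite{WJD07}, and we include a proof in the form required here.

\begin{proposition}\label{prop:lower}
If $t\in\cJ_n$, then
\[
-\frac1n\leq t\leq\frac{H_n-1}{n-1}.
\]
\end{proposition}

\begin{proof}
Put $h_-(x)=\min_j|x_j|^2$ and $h_+(x)=\max_j|x_j|^2$.
By invariance of the Haar measure on the unitary group, there are constants $b_\pm$ such that $\int h_\pm(U^*x)\,dU=b_\pm\|x\|^2$ for all $x$.
The minimum and the maximum of $n$ independent exponential variables with mean $1$ have expectations $1/n$ and $H_n$.
Integrating over $x$ with respect to $\gamma$, we find that $nb_-=1/n$ and $nb_+=H_n$.

Let $\varepsilon>0$.
By uniform continuity, we can approximate the Haar integral by a finite sum: there are unitaries $U_1,\ldots,U_r$ and weights $\alpha_k\geq0$ with sum $1$ such that
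\[
\Bigl|\sum_k\alpha_kh_\pm(U_k^*x)-b_\pm\Bigr|\leq\varepsilon\qquad\text{for all unit vectors } x .
\]
Let $E^k_j$ be the projection onto the $j$th column of $U_k$.
Since $h_-(U_k^*x)\leq\langle x,E^k_jx\rangle\leq h_+(U_k^*x)$, we have for every $\bj$
\[
(b_--\varepsilon)I\leq\sum_k\alpha_kE^k_{j_k}\leq(b_++\varepsilon)I .
\]
If $(G_\bj)$ is a joint POVM for the $\Phi_t(E^k)$, then
\[
\sum_\bj\Tr\Bigl(G_\bj\sum_k\alpha_kE^k_{j_k}\Bigr)=\sum_k\alpha_k\sum_{j=1}^n\Tr\bigl(\Phi_t(E^k_j)E^k_j\bigr)=1+(n-1)t .
\]
The left hand side lies between $n(b_--\varepsilon)$ and $n(b_++\varepsilon)$.
Letting $\varepsilon\to0$, we obtain $1/n\leq1+(n-1)t\leq H_n$, which is the claim.
\end{proof}

\section{An optimal dilation}\label{sec:optimal}

For $z\in\bC$ put $\sgn z=z/|z|$, with $\sgn0=1$.
Given a unit vector $p\in\bC^n$, a number $s>0$ and a sign $\sigma\in\{1,-1\}$, we define $R^\sigma_{p,s}\colon\bC^n\to\bC^n$ by
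\[
R^\sigma_{p,s}(x)=x+i\sigma\sqrt s\,\sgn(\langle p,x\rangle)\,p .
\]
This map moves the coordinate $\langle p,x\rangle$ a distance $\sqrt s$ in the complex plane, at a right angle to its position vector.

\begin{lemma}\label{lem:step}
The maps $R^\sigma_{p,s}$ have the following properties.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item For every $x\in\bC^n$,
\[
\frac12\sum_{\sigma=\pm1}R^\sigma_{p,s}(x)R^\sigma_{p,s}(x)^*=xx^*+s\,pp^* .
\]
\item For either sign $\sigma$, the image of $\gamma$ under $R^\sigma_{p,s}$ has density $e^s\,\mathbf 1_{\{|\langle p,x\rangle|^2>s\}}$ with respect to $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the terms that are linear in $\sigma$ cancel.
For (2), write a vector with law $\gamma$ as $\sqrt u\,e^{i\vartheta}p+y$, where $y\perp p$ and $u,\vartheta,y$ are independent.
Its image is
\[
(\sqrt u+i\sigma\sqrt s)\,e^{i\vartheta}p+y=\sqrt{u+s}\,e^{i\vartheta'}p+y,\qquad\vartheta'=\vartheta+\sigma\arctan\sqrt{s/u}.
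\]
Given $(u,y)$, the angle $\vartheta'$ is uniform modulo $2\pi$.
So $u+s$, $\vartheta'$ and $y$ are independent, and the only change in the law is that $u$, with density $e^{-v}$ on $v>0$, is replaced by $u+s$, with density $e^se^{-v}$ on $v>s$.
\end{proof}

\begin{theorem}\label{thm:negative}
For every $n\geq2$ we have $-\frac1n\in\cG_n$.
\end{theorem}

\begin{proof}
Fix $s>0$ and put
\[
q=e^{-s},\qquad\kappa=\frac{qs}{1-q}=\frac{s}{e^s-1}.
\]
We shall verify \eqref{eq:criterion} with $t=-\kappa/n$ for an arbitrary tight frame $(p_j,w_j)_{j=1}^m$.
This suffices, because $\kappa\to1$ as $s\to0$ and $\cG_n$ is closed.

For a finite measure $\mu$, let $T_j\mu$ be the average of the images of $\mu$ under $R^{1}_{p_j,s}$ and $R^{-1}_{p_j,s}$.
Put $T=\sum_jw_jT_j$.
These maps are linear and send probability measures to probability measures.
By Lemma \ref{lem:step}(1) and \eqref{eq:tight}, every probability measure $\mu$ with finite second moments satisfies
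\begin{equation}\label{eq:drift}
M(T_j\mu)=M(\mu)+sP_j,\qquad M(T\mu)=M(\mu)+\frac snI .
\end{equation}

Let $\nu_j$ be $\gamma$ conditioned on the set $\{x:|\langle p_j,x\rangle|^2\leq s\}$, which has measure $1-q$.
By Lemma \ref{lem:step}(2), $qT_j\gamma$ is the restriction of $\gamma$ to the complement of this set. Thus
\begin{equation}\label{eq:split}
\gamma=(1-q)\nu_j+qT_j\gamma .
\end{equation}
Applying $M$ gives $I=(1-q)M(\nu_j)+q(I+sP_j)$, that is,
\begin{equation}\label{eq:Mnu}
M(\nu_j)=I-\kappa P_j .
\end{equation}

Now average \eqref{eq:split} with the weights $w_j$.
Writing $\nu=\sum_jw_j\nu_j$, we get $\gamma=(1-q)\nu+qT\gamma$.
Iterating this identity $N$ times,
\[
\gamma=(1-q)\sum_{k=0}^{N-1}q^kT^k\nu+q^NT^N\gamma .
\]
The last term has total mass $q^N$, which tends to $0$.
Hence the probability measures
\[
\mu_j=(1-q)\sum_{k=0}^\infty q^kT^k\nu_j
\]
satisfy $\sum_jw_j\mu_j=\gamma$.
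Moreover, $(1-q)\sum_kkq^k=q/(1-q)$, so \eqref{eq:drift} and \eqref{eq:Mnu} give
\[
M(\mu_j)=(1-q)\sum_{k=0}^\infty q^k\Bigl(I-\kappa P_j+\frac{ks}nI\Bigr)=I-\kappa P_j+\frac\kappa nI=I-\frac\kappa n(nP_j-I).
\]
This proves \eqref{eq:criterion}.
\end{proof}

We can now settle the negative half of Problem \ref{prob:main}.

\begin{theorem}\label{thm:main}
Let $n\geq2$. A negative constant $c$ is admissible if and only if $c\leq-n$.
In particular, if $A$ is a tuple of traceless selfadjoint $n\times n$ matrices with joint numerical range in a product of simplices $K$, then $A\prec-nB$ for a commuting selfadjoint tuple $B$ with joint spectrum in $K$.
\end{theorem}

\begin{proof}
Theorem \ref{thm:negative} and Lemma \ref{lem:criterion} give $[-\frac1n,0]\subseteq\cJ_n$.
By Proposition \ref{prop:lower}, $\cJ_n$ contains no number smaller than $-\frac1n$.
Now apply Proposition \ref{prop:equiv}.
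\end{proof}

Because all POVMs are covered, the theorem applies to the semispectral measures of contractions which are not normal.

\begin{corollary}\label{cor:powers}
Let $A_1,\ldots,A_d$ be arbitrary $n\times n$ contractions.
Then there are commuting unitaries $U_1,\ldots,U_d$ on a Hilbert space containing $\bC^n$ such that
\[
A_k^l=(n+1)\tau(A_k^l)I-n\,P_{\bC^n}U_k^l\big|_{\bC^n},\qquad k=1,\ldots,d,\quad l\geq0 .
\]
\end{corollary}

\begin{proof}
By Sz.-Nagy's theorem there are UCP maps $\phi_k\colon C(\bT)\to M_n$ with $\phi_k(z^l)=A_k^l$ for all $l\geq0$.
Apply Proposition \ref{prop:equiv}(3) with $t=-1/n$, and put $U_k=\rho_k(z)$.
\end{proof}

\section{Dilations with a positive scale}\label{sec:positive}

To obtain positive values of $t$, we use steps of random size and record the direction of the step that contributes the most.
Fix a tight frame $(p_j,w_j)_{j=1}^m$.
Let $S,V,J,\sigma$ be independent random variables with the following laws: $S$ is exponential with mean $1$, $V$ has density $nv^{n-1}$ on $(0,1)$, $\bP(J=j)=w_j$, and $\sigma$ is a uniform sign.

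\begin{lemma}\label{lem:stationary}
If $g$ has law $\gamma$ and is independent of $(S,V,J,\sigma)$, then $\sqrt V\,R^\sigma_{p_J,S}(g)$ has law $\gamma$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:step}(2) and \eqref{eq:tight}, the density of $y=R^\sigma_{p_J,S}(g)$ with respect to $\gamma$ is
\[
\sum_jw_j\int_0^\infty e^{-s}e^s\,\mathbf 1_{\{|\langle p_j,x\rangle|^2>s\}}\,ds=\sum_jw_j|\langle p_j,x\rangle|^2=\frac{\|x\|^2}n .
\]
So the law of $y$ is unitarily invariant, and $\|y\|^2$ has the gamma distribution with shape $n+1$.
The variable $V$ is independent of $y$ and has the beta distribution with parameters $(n,1)$.
By the beta--gamma identity, $V\|y\|^2$ has the gamma distribution with shape $n$, which is the law of $\|g\|^2$.
A unitarily invariant law is determined by the law of the norm, so $\sqrt V\,y$ has law $\gamma$.
\end{proof}

Define
\begin{equation}\label{eq:lambda}
\xi(y)=\int_y^\infty\frac{e^{-u}}u\,du,\qquad\lambda_n=\frac1n\int_0^\infty\bigl(1-e^{-n\xi(y)}\bigr)\,dy .
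\end{equation}
The number $\lambda_n$ is the mean of the largest part of a Poisson--Dirichlet partition with parameter $n$ (see \cite[Chapter 9]{Kin93}), although we shall not use this fact.

\begin{theorem}\label{thm:positive}
For every $n\geq2$ we have $\lambda_n\in\cG_n$.
Consequently, the set of admissible constants is $(-\infty,-n]\cup[c_n,\infty)$, where
\[
\frac{n-1}{H_n-1}\leq c_n\leq\frac1{\lambda_n}.
\]
\end{theorem}

\begin{proof}
Let $(S_k,V_k,J_k,\sigma_k)$, $k\geq1$, be independent copies of $(S,V,J,\sigma)$, and put
\[
a_k=V_1\cdots V_kS_k .
\]
Fix $N\geq1$. Let $g_{N+1}$ have law $\gamma$ and be independent of all these variables, and define
\[
g_k=\sqrt{V_k}\,R^{\sigma_k}_{p_{J_k},S_k}(g_{k+1}),\qquad k=N,N-1,\ldots,1 .
\]
By Lemma \ref{lem:stationary}, every $g_k$ has law $\gamma$.
Let $\cF$ be the $\sigma$-algebra generated by all the $S_k$, $V_k$ and $J_k$.
The sign $\sigma_k$ is independent of $\cF$ and $g_{k+1}$ together, so Lemma \ref{lem:step}(1) gives
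\[
\bE[g_kg_k^*\mid\cF]=V_k\bigl(S_kP_{J_k}+\bE[g_{k+1}g_{k+1}^*\mid\cF]\bigr).
\]
Since $\bE[g_{N+1}g_{N+1}^*\mid\cF]=I$, it follows that
\begin{equation}\label{eq:shot}
\bE[g_1g_1^*\mid\cF]=\sum_{k=1}^Na_kP_{J_k}+V_1\cdots V_N\,I .
\end{equation}

Let $k_*$ be the first index at which $\max_{k\leq N}a_k$ is attained, and put $L=J_{k_*}$.
The index $k_*$ depends only on the sequence $(S_k,V_k)_k$.
Given this sequence, $L$ and the $J_k$ with $k\neq k_*$ are independent, and each has law $(w_j)$.
In particular, $L$ is independent of $(S_k,V_k)_k$, and $\bP(L=j)=w_j$.

Let $\mu_j$ be the law of $g_1$ conditioned on $L=j$, so that $\sum_jw_j\mu_j=\gamma$.
The event $L=j$ belongs to $\cF$.
When we average \eqref{eq:shot} over this event, $P_{J_{k_*}}$ becomes $P_j$, and every other $P_{J_k}$ is replaced by its mean $I/n$. Hence
\[
M(\mu_j)=m_NP_j+bI,\qquad m_N=\bE\max_{k\leq N}a_k,
\]
where the scalar $b$ does not depend on $j$.
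Averaging over $j$ shows that $m_N/n+b=1$.
Thus \eqref{eq:criterion} holds with $t=m_N/n$.
This number does not depend on the frame, so $m_N/n\in\cG_n$.

It remains to compute $\lim_Nm_N$.
The variables $-\log V_k$ are independent and exponential with mean $1/n$.
Therefore the points $(-\log(V_1\cdots V_k),S_k)$ form a Poisson process on $(0,\infty)^2$ with intensity $n\,dr\,e^{-s}ds$.
The number of $k$ with $a_k>y$ is the number of points in the region $s>ye^r$, so it is a Poisson variable with mean
\[
n\int_0^\infty\exp(-ye^r)\,dr=n\xi(y).
\]
It follows that $\bP(\sup_ka_k>y)=1-e^{-n\xi(y)}$.
By monotone convergence, $m_N\to\bE\sup_ka_k=n\lambda_n$.
Since $\cG_n$ is closed, $\lambda_n\in\cG_n$.

By Lemma \ref{lem:criterion}, Proposition \ref{prop:lower} and Theorem \ref{thm:negative}, we conclude that $\cJ_n=[-\frac1n,t_n]$ with $\lambda_n\leq t_n\leq\frac{H_n-1}{n-1}$.
Proposition \ref{prop:equiv} gives the last assertion, with $c_n=1/t_n$.
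\end{proof}

\section{Hidden variable models}

We now translate the results into statements about entangled states.
Let $\Tr_1$ be the partial trace over the first factor of $\bC^n\otimes\bC^n$.

\begin{definition}
A density matrix $D$ on $\bC^n\otimes\bC^n$ has a \emph{local hidden state model for all POVMs} if there are a probability space $(\Omega,\mu)$ and a measurable family $(D_\omega)_{\omega\in\Omega}$ of density matrices on $\bC^n$ with the following property: for every POVM $E$ there are measurable functions $f_j\geq0$, with $\sum_jf_j=1$, such that
\[
\Tr_1\bigl[(E_j\otimes I)D\bigr]=\int f_j(\omega)D_\omega\,d\mu(\omega)\qquad\text{for all } j .
\]
\end{definition}

For such a state and any two POVMs $E$ and $E'$,
\[
\Tr\bigl[(E_j\otimes E'_l)D\bigr]=\int f_j(\omega)\Tr(E'_lD_\omega)\,d\mu(\omega).
\]
This is a local hidden variable model.
Hence no choice of local POVMs on a single copy of $D$ violates a Bell inequality.

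Besides the Werner states \eqref{eq:Werner}, we consider the \emph{isotropic states}
\[
Y_\eta=\eta\,\zeta\zeta^*+(1-\eta)\frac I{n^2},\qquad\zeta=\frac1{\sqrt n}\sum_{j=1}^ne_j\otimes e_j .
\]

\begin{theorem}\label{thm:LHS}
Let $n\geq2$ and $0\leq\eta\leq1$.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item The Werner state $W_\eta$ has a local hidden state model for all POVMs if and only if $\eta\leq1-\frac1n$.
\item The isotropic state $Y_\eta$ has such a model if $\eta\leq\lambda_n$, and has none if $\eta>\frac{H_n-1}{n-1}$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $X\in M_n$ we have $\Tr_1[(X\otimes I)F]=X$ and $\Tr_1[(X\otimes I)\zeta\zeta^*]=\frac1nX^{\mathsf T}$. Therefore
\[
\Tr_1\bigl[(X\otimes I)W_\eta\bigr]=\frac1n\Phi_{-\eta/(n-1)}(X),\qquad\Tr_1\bigl[(X\otimes I)Y_\eta\bigr]=\frac1n\Phi_\eta(X^{\mathsf T}).
\]
Put $t=-\eta/(n-1)$ in the first case and $t=\eta$ in the second.
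Transposition permutes the POVMs.
So in both cases a model is a family $(\mu,D_\omega)$ such that for every POVM $E$ one can write $\frac1n\Phi_t(E_j)=\int f_jD_\omega\,d\mu$, with $f_j\geq0$ and $\sum_jf_j=1$.

If $t\in\cG_n$, then \eqref{eq:response} provides a model, with
\[
\Omega=\bC^n\setminus\{0\},\qquad d\mu(x)=\frac{\|x\|^2}n\,d\gamma(x),\qquad D_x=\frac{xx^*}{\|x\|^2}.
\]
Conversely, suppose that a model exists, and let $f^k_j$ be the functions attached to POVMs $E^1,\ldots,E^r$.
Then $G_\bj=n\int\prod_kf^k_{j_k}(\omega)D_\omega\,d\mu(\omega)$ is a joint POVM for the $\Phi_t(E^k)$, so $t\in\cJ_n$.
Both statements now follow from the inclusions
\[
\Bigl[-\frac1n,\lambda_n\Bigr]\subseteq\cG_n\subseteq\cJ_n\subseteq\Bigl[-\frac1n,\frac{H_n-1}{n-1}\Bigr].\qedhere
\]
\end{proof}

The hidden states $D_x$ are uniformly distributed pure states, just as in \cite{Wer89}.
Only the response functions $f_j$ had to be changed.

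\section{The size of the positive dilation constant}

The two bounds in Theorem \ref{thm:positive} agree to leading order.

\begin{corollary}\label{cor:asymp}
For every $n\geq2$,
\[
\frac{\log n-\log(1+\log n)-1}{n}\leq\lambda_n\leq\frac1{c_n}\leq\frac{\log n}{n-1}.
\]
In particular, $c_n=(1+o(1))\,n/\log n$ as $n\to\infty$.
\end{corollary}

\begin{proof}
Since $H_n-1\leq\log n$, only the first inequality needs a proof.
By Jensen's inequality,
\[
\xi(y)=e^{-y}\int_0^\infty\frac{e^{-v}}{y+v}\,dv\geq\frac{e^{-y}}{1+y}.
\]
Put $a=n/(1+\log n)$, so that $1\leq a\leq n$.
For $0<y\leq\log a$ we get $n\xi(y)\geq ae^{-y}$. Hence
\[
n\lambda_n\geq\int_0^{\log a}\bigl(1-e^{-ae^{-y}}\bigr)\,dy=\log a-\int_1^a\frac{e^{-u}}u\,du\geq\log a-1 .\qedhere
\]
\end{proof}

\begin{example}
Let $n=2$.
The map $\Phi_{-1}(X)=\Tr(X)I-X$ sends POVMs to POVMs, and $\Phi_{1/2}=\Phi_{-1/2}\circ\Phi_{-1}$.
Theorem \ref{thm:negative} and Proposition \ref{prop:lower} therefore give $\cG_2=\cJ_2=[-\frac12,\frac12]$ and $c_2=2$.
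This recovers the theorem of \cite{Ren24,ZC24}.
\end{example}

\begin{example}
Let $n=3$.
The Werner state has a local hidden state model for all POVMs exactly up to $\eta=2/3$, whereas the models of \cite{Bar02} and \cite{NG20} reach $8/27\approx0.296$ and $43/108\approx0.398$.
For the isotropic state, numerical integration of \eqref{eq:lambda} gives $\lambda_3\approx0.392$.
This lies between the value $8/27$ of \cite{APBTA07} and the upper bound $5/12\approx0.417$.
\end{example}

What remains of Problem \ref{prob:main} is to decide whether $c_n=\frac{n-1}{H_n-1}$ for $n\geq3$, that is, whether orthonormal bases are extremal for positive constants as well.
Theorem \ref{thm:main} and Corollary \ref{cor:asymp} lead us to expect that they are.

\end{document}
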